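# Universal quadratic forms of bounded rank: finiteness in every degree except 2 and 4

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix a degree $d\ne2,4$ and a rank $r$. We prove that only finitely many totally real number fields of degree $d$ admit a universal quadratic form of rank $r$. The result holds for all orders, and for lattices that need not be free or classical. For orders, both excluded degrees are true exceptions: we construct infinitely many quartic orders with a universal diagonal form in 12 variables. We also show that only $O(X^\varepsilon)$ quartic fields of discriminant at most $X$ admit a universal form of rank $r$.

## 1. Introduction

Let $\mathcal O$ be an order in a totally real number field $F$, and let $\mathcal O^+$ be its set of totally positive elements. A *quadratic $\mathcal O$-lattice of rank $r$* is a finitely generated $\mathcal O$-module $L$ spanning $F^r$, together with a totally positive definite quadratic form $Q$ on $F^r$ such that $Q(L)\subset\mathcal O$. It is *universal* if $Q(L)\supset\mathcal O^+$. Let $m(\mathcal O)$ be the least rank of a universal lattice, and put $m(F)=m(\mathcal O_F)$. A basic problem is to determine which fields satisfy $m(F)\le r$.

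### Previous results

*Existence of fields with large $m(F)$.* Blomer and Kala [BK, Ka1] showed that $m(F)$ is unbounded in degree 2, and Yatsyna [Ya1] did so in degree 3. Kala [Ka2] treated all degrees divisible by 2 or 3. Yatsyna [Ya2] recently treated every degree $d\geq 2$, using cyclic fields of prime conductor.

*Density.* The fields with $m(F)\le r$ have density zero among real quadratic fields (Kala–Yatsyna–Żmija [KYZ]), among multiquadratic fields of given degree (Man [Man]), and among cubic fields of unit signature rank at least 2 (Oller [Ol]).

*Finiteness.* In each degree, only finitely many fields have $m(F)\le3$ (Kala–Yatsyna [KY2]). Kala, Kominers, Oller and Yatsyna [KKOY] proved Kitaoka's conjecture by showing that exactly three fields have a universal classical ternary form. Only finitely many quadratic fields have $m(F)\le7$ (Kim–Kim–Park [KKP]), but infinitely many have $m(F)\le8$ (B. M. Kim [Ki]). For arbitrary $r$, finiteness was known under additional hypotheses, notably for fields of given degree whose codifferent has a totally positive generator [Ya1, KM, Ol], and for cubic fields with units of all signatures [Ol].

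To our knowledge, for general $r$ even density zero was not known in any degree $d\ge3$.

### New results

Fields and orders are counted up to isomorphism.

**Theorem A.** *Let $d\notin\{2,4\}$ and $r\ge1$. Only finitely many totally real orders of degree $d$ satisfy $m(\mathcal O)\le r$. In particular, $m(F)\to\infty$ as $F$ runs through all totally real fields of degree $d$.*

**Theorem B.** *Let $r\ge1$. There is a finite set of real quadratic fields such that all but finitely many totally real quartic fields with $m(F)\le r$ contain one of them. For every $\varepsilon>0$, the number of totally real quartic fields with $m(F)\le r$ and discriminant at most $X$ is $O_{r,\varepsilon}(X^\varepsilon)$.*

We prove both theorems more generally for lattices that are only required to represent $M\mathcal O^+$, for a fixed integer $M\ge1$.

The exception in degree 4 is real. Let $\varphi=(1+\sqrt5)/2$, and let $\mathsf F_n$ be the Fibonacci numbers.

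**Theorem C.** *For $n\ge2$, let $\xi$ be a root of $X^2+(\varphi^{2n+1}-1)X+\varphi^{2n}$. Then $\mathcal O_n=\mathbb Z[\varphi,\xi]$ is a totally real quartic order of discriminant $125(\mathsf F_{2n+1}-2)^2$. The elements $x=-\varphi\xi$ and $y=1-\xi$ are totally positive units, and the diagonal form*
$$\langle1,1,1,\;x,x,x,\;y,y,y,\;xy,xy,xy\rangle$$
*is universal over $\mathcal O_n$. The order is maximal if $\mathsf F_{2n+1}-2$ is squarefree and prime to $5$.*

**Corollary D.**

1. *There are infinitely many totally real orders of degree $d$ with universal lattices of bounded rank if and only if $d=2$ or $d=4$.*
2. *For all $d\ge2$ and $r\geq 1$, the fields with $m(F)\le r$ have density zero among totally real fields of degree $d$, ordered by discriminant.*
3. *In each degree $d\neq 2,4$, only finitely many totally real orders have at most a given number of indecomposables modulo totally positive units.*

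*Proof.* Part 1 follows from Theorems A and C and [Ki]. Part 2 follows from Theorems A and B and [KYZ], since there are infinitely many totally real fields of each degree $d\geq2$, and $\gg X^{1/2}$ real biquadratic fields of discriminant at most $X$.

For part 3, recall that an element of $\mathcal O^+$ is indecomposable if it is not a sum of two elements of $\mathcal O^+$. If there are $\iota$ classes of indecomposables, there are at most $2^d\iota$ classes modulo squares of units. Every sum of squares in $\mathcal O$ is a sum of at most $P(d)$ squares, where $P(d)$ depends only on $d$ [KY1]. Writing elements as sums of indecomposables gives the standard bound $m(\mathcal O)\le2^dP(d)\iota$, and Theorem A applies. ∎

Our proofs of Theorems A and B are ineffective, and they say nothing about fields of unbounded degree. We also do not prove unconditionally that infinitely many $\mathcal O_n$ are maximal. Proposition 6.1 proves this under a hypothesis on Wall–Sun–Sun primes.

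### Method

We view an order as a lattice in $\mathbb R^d$ and study limits of its diagonal rescalings. Having a universal form of bounded rank passes to such limits in a suitable sense, and forces them to be algebraic. The limits therefore form a closed set consisting of countably many diagonal orbits. Baire's theorem then produces a very degenerate limit. Near it, the fact that two of any three nonzero real numbers have the same sign shows that our fields are quadratic extensions of one fixed field $K$. Algebraicity finally forces the unit rank of $K$ to be at most 1.

We use Minkowski's theorems, Minkowski reduction and Mahler's compactness criterion as in [Ca].

## 2. Lattices whose positive points are values of a quadratic map

From now on, a *lattice in $\mathbb R^d$* is a discrete subgroup of rank $d$. The space of lattices is $\mathrm{GL}_d(\mathbb R)/\mathrm{GL}_d(\mathbb Z)$, with its usual topology. For a lattice $\Lambda$, put $\Lambda^+=\Lambda\cap\mathbb R_{>0}^d$, and let $\Lambda^*$ be the dual lattice. A subspace is *rational* for $\Lambda$ if it is spanned by vectors of $\Lambda$.

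Let $A$ be the group of all positive diagonal matrices. For $I\subset\{1,\dots,d\}$, let $\mathbb R^I$ be the corresponding coordinate subspace. We embed totally real orders of degree $d$ in $\mathbb R^d$ by their real embeddings $\sigma_1,\dots,\sigma_d$.

**Definition.** Let $N\ge1$ be an integer. A lattice $\Lambda\subset\mathbb R^d$ is *$N$-quadratic* if there are $s\le N$ and positive semidefinite quadratic forms $q_1,\dots,q_d$ on $\mathbb R^s$, with positive definite sum, such that $q=(q_1,\dots,q_d)$ satisfies
$$N\Lambda^+\subset q(\mathbb Z^s)\subset\Lambda .$$

This property is invariant under $A$ and under permutations of the coordinates. If a quadratic $\mathcal O$-lattice $(L,Q)$ of rank at most $r$ represents all of $M\mathcal O^+$, then $\mathcal O$ is $N$-quadratic for $N=Mrd$. To see this, choose a $\mathbb Z$-basis of $L$ and take $q_i=\sigma_i\circ Q$. So Theorem A follows from the next statement, which we prove in Sections 2–5.

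**Theorem 2.1.** *Fix $d$ and $N$. Every infinite sequence of pairwise non-isomorphic $N$-quadratic totally real orders of degree $d$ has a subsequence whose fraction fields are quadratic extensions of one field $K$ with $[K:\mathbb Q]\le2$.*

We need three properties of $N$-quadratic lattices. We may assume $d\ge2$.

**Lemma 2.2.** *The set of $N$-quadratic lattices is closed.*

*Proof.* Let $\Lambda_k=g_k\Lambda$ be $N$-quadratic, with $g_k\to1$ in $\mathrm{GL}_d(\mathbb R)$. Let $q^{(k)}$ be the associated maps, and put $t_k=\sum_iq_i^{(k)}$. We may assume that $s$ is constant and that the standard basis $\mathbf e_1,\dots,\mathbf e_s$ is Minkowski reduced for every $t_k$. Then
$$t_k(z)\ge c\sum_jz_j^2\,t_k(\mathbf e_j)\tag{1}$$
with $c=c(s)>0$. Pass to a subsequence such that $t_k(\mathbf e_j)$ is bounded for $j\le s'$ and tends to infinity for $j>s'$.

The restriction of $g_k^{-1}q^{(k)}$ to $\mathbb R^{s'}$ is a homogeneous quadratic polynomial with coefficients in $\Lambda$. These coefficients are bounded, because the $q_i^{(k)}$ are semidefinite. Along a further subsequence, the restriction is therefore a fixed map $q$.

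We have $q(\mathbb Z^{s'})\subset\Lambda$. The components of $q$ are limits of positive semidefinite forms, so they are positive semidefinite. Their sum is definite, since $q(z)=0$ implies $q^{(k)}(z)=0$.

Let $\alpha\in\Lambda^+$. For large $k$ we have $g_k\alpha\in\Lambda_k^+$, so $Ng_k\alpha=q^{(k)}(z_k)$ for some $z_k\in\mathbb Z^s$. The numbers $t_k(z_k)$ are bounded. By (1), $z_k\in\mathbb Z^{s'}$ for large $k$, and then $q(z_k)=N\alpha$. ∎

**Lemma 2.3.** *Let $\Lambda=g\mathbb Z^d$ be $N$-quadratic. Each row of $g$ is a real multiple of a vector with algebraic entries. In particular, the $N$-quadratic lattices form countably many $A$-orbits.*

*Proof.* Write $q=gG$, where the components $G_1,\dots,G_d$ of $G$ are integral quadratic forms. Put
$$P(y)=\det\Big(\sum_jy_jG_j\Big)\in\mathbb Q[y_1,\dots,y_d].$$
Let $g_1,\dots,g_d$ be the rows of $g$. If $y=\sum_ic_ig_i$, then $\sum_jy_jG_j=\sum_ic_iq_i$. Taking all $c_i=1$ shows that $P\ne0$.

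If some $c_i$ is negative, the open cone $\{v\in\mathbb R^d_{>0}:c\cdot v<0\}$ is nonempty, so it meets $N\Lambda$. Hence $\sum_j c_jq_j$ takes a negative value.

Now suppose that $c_i=0$ and all $c_j\ge0$. The form $\sum_j c_jq_j$ is positive semidefinite, and it is a limit of forms that take negative values. So it is singular. It follows that $P$ vanishes on the hyperplane $H_i$ spanned by the $g_j$ with $j\ne i$.

Every linear factor of a nonzero rational polynomial is proportional to a form with algebraic coefficients. Thus each $H_i$ is defined over the real algebraic numbers, and so is $\mathbb Rg_i=\bigcap_{j\ne i}H_j$. ∎

The third property comes from counting short vectors of a trace form, an idea used in [Ya1].

**Lemma 2.4.** *There is a constant $C=C(d,N)$ with the following property. Let $\Lambda=a\mathcal O$, where $a\in A$ and $\mathcal O$ is an $N$-quadratic order. If the open box $\prod_i(0,b_i)$ contains no point of $\Lambda$, then*
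$$b_1\cdots b_d\le C\operatorname{covol}(\Lambda).$$

*Proof.* By Dirichlet's unit theorem, for each $i$ there is a totally positive unit that is less than 1 in all coordinates but the $i$-th. So the box acquires a lattice point if $b_i$ is made large enough.

Increase $b_1,\dots,b_d$ in turn as far as possible, keeping the open box empty. Then rescale by $A$ so that the box is $(0,1)^d$. For each $i$ there is now a point of $\Lambda$ with $i$-th coordinate 1 and all other coordinates in $(0,1)$. The sum $w$ of these $d$ points lies in $[1,d]^d$.

Some translate of $[0,1)^d$ contains at least $1/\operatorname{covol}(\Lambda)$ lattice points. Taking differences, there are at least that many $v\in\Lambda\cap(-1,1)^d$. For each of them $w+v\in\Lambda^+$. So $N(w+v)=q(z)$ for some $z\in\mathbb Z^s$ with
$$t(z):=\sum_iq_i(z)\le Nd(d+1).$$

A nonzero point of $\Lambda$ has no zero coordinate. Hence for $0\ne z\in\mathbb Z^s$ we have $q(z)\in\Lambda^+$. As the box is empty, $t(z)\ge1$. Packing balls of radius $1/2$ for the norm $\sqrt t$ gives
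$$1/\operatorname{covol}(\Lambda)\le\big(1+2\sqrt{Nd(d+1)}\big)^N.\qquad∎$$

## 3. A degenerate limit

The rescaling in the next lemma goes back to Davenport [Da].

**Lemma 3.1.** *Let $\Lambda_k\subset\mathbb R^n$ be lattices with successive minima $\lambda_{1,k}\le\dots\le\lambda_{n,k}$. Suppose that $\lambda_{s,k}/\lambda_{s+1,k}\to0$ for some $1\le s<n$. Then, along a subsequence, there are positive diagonal matrices $a_k$ such that $a_k\Lambda_k$ converges to a lattice with a rational coordinate subspace of dimension $s$.*

*Proof.* Choose a basis of $\Lambda_k$ whose $j$-th vector has length $\asymp\lambda_{j,k}$. Divide that vector by $\lambda_{j,k}$, and let $M_k$ be the matrix with the resulting columns. By Minkowski's second theorem, we may assume that $M_k$ converges to an invertible matrix.

Permute the coordinates so that all leading principal minors of the limit are nonzero. For large $k$ we then have $M_k=P_kU_k$, where $U_k$ is upper unipotent and $P_k$ converges to an invertible lower triangular matrix.

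Put $a_k=\operatorname{diag}(\lambda_{1,k}^{-1},\dots,\lambda_{n,k}^{-1})$. The lattice $a_k\Lambda_k$ has basis matrix
$$(a_kP_ka_k^{-1})(a_kU_ka_k^{-1}).$$
The first factor is lower triangular, with entries $(P_k)_{ij}\lambda_{j,k}/\lambda_{i,k}$. These are bounded, have nonzero limits for $i=j$, and tend to zero for $j\le s<i$. The second factor becomes bounded after right multiplication by a suitable integral upper unipotent matrix.

So a subsequence of the lattices converges. The limit has a basis whose first $s$ vectors lie in $\mathbb R^{\{1,\dots,s\}}$. ∎

Now fix a sequence of orders $\mathcal O_k\subset F_k$ as in Theorem 2.1. There are only finitely many orders of given degree and bounded discriminant, so $\operatorname{disc}\mathcal O_k\to\infty$.

The first minimum of $\mathcal O_k$ is bounded, because $1\in\mathcal O_k$. The last minimum tends to infinity. Passing to a subsequence, we find $e$ with $1\le e<d$ such that the first $e$ minima are bounded and the others tend to infinity.

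Let $K_k$ be the $\mathbb Q$-span of $e$ independent vectors attaining the first $e$ minima. Any bounded sequence $\alpha_k\in\mathcal O_k$ satisfies $\alpha_k\in K_k$ for large $k$. Apply this to 1 and to the pairwise products of the spanning vectors. It shows that $K_k$ is a subfield of $F_k$ for large $k$.

The orders $\mathcal O_k\cap K_k$ contain $e$ independent bounded elements, so they have bounded discriminant. Passing to a subsequence again, we may assume that
$$K_k=K,\qquad\mathcal O_k\cap K=\mathcal R,\qquad[F_k:K]=\ell=d/e\ge2,$$
with $K$ and $\mathcal R$ fixed.

Let $\tau_1,\dots,\tau_e$ be the embeddings of $K$. Number the embeddings of $F_k$ so that those above $\tau_j$ are indexed by a fixed set $J_j$ of size $\ell$. Then $K$ acts on $\mathbb R^d$ by fixed diagonal matrices.

Let $\mathcal X$ be the closure of $\bigcup_kA\mathcal O_k$ in the space of lattices. By Lemmas 2.2 and 2.3, it is a countable union of $A$-orbits.

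Every $\Lambda\in\mathcal X$ is an $\mathcal R$-module, since this is a closed condition. If $\mathbb R^I$ is rational for $\Lambda$, then $\mathbb Q\Lambda\cap\mathbb R^I$ is a $K$-vector space and a $\mathbb Q$-form of $\mathbb R^I$. Consequently,
$$|I\cap J_1|=\dots=|I\cap J_e|.\tag{2}$$

**Proposition 3.2.** *There are $\Lambda\in\mathcal X$ and a nonzero $\delta\in\Lambda^*$ that has at most one nonzero coordinate in each $J_j$.*

*Proof.* A *flag* for a lattice $\Lambda$ is a chain
$$\emptyset=I_0\subsetneq I_1\subsetneq\dots\subsetneq I_s=\{1,\dots,d\}$$
such that every $\mathbb R^{I_j}$ is rational. Its *blocks* are $B_j=I_j\setminus I_{j-1}$. Its *pieces* are the lattices $\Lambda^{(j)}\subset\mathbb R^{B_j}$ obtained by projecting $\Lambda\cap\mathbb R^{I_j}$. We use the following fact.

$(*)$ If a sequence of lattices has a common flag and the pieces converge, then a subsequence converges to a lattice with that flag and the limiting pieces.

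Indeed, choose block triangular basis matrices with convergent diagonal blocks. Integral column operations make the other blocks bounded.

*Step 1: a bounded orbit.* By Lemma 3.1, some lattice in $\mathcal X$ has a flag with $|I_1|=e$. Among all such lattices and flags, choose $\Lambda_0$ and a flag with $s$ maximal. Put
$$H=\Big\{a\in A:\prod_{i\in B_j}a_i=1\text{ for every }j\Big\}.$$

We claim that $H\Lambda_0$ is relatively compact. Suppose not. By $(*)$ and Mahler's criterion, the orbit of some piece $\Lambda_0^{(j)}$ contains lattices whose first minimum tends to zero. Their covolume is fixed, so along a subsequence some ratio of consecutive minima tends to zero.

Apply Lemma 3.1 in the block $B_j$, leave the other coordinates unchanged, and use $(*)$. We obtain a lattice in $\mathcal X$ for which our flag can be refined by a set $I'$ with $I_{j-1}\subsetneq I'\subsetneq I_j$. By (2), $e$ divides $|I'|$, so $j\ne1$. This contradicts the maximality of $s$.

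*Step 2: a compact orbit.* Choose a minimal nonempty closed $H$-invariant subset $Z$ of the compact set $\overline{H\Lambda_0}$. All lattices in $Z$ have our flag, and corresponding pieces have equal covolumes. So two lattices in $Z$ that lie in one $A$-orbit lie in one $H$-orbit.

Therefore $Z$ is a countable union of compact sets $E\Lambda$, with $E\subset H$ compact and $\Lambda\in Z$. By Baire's theorem, one of these sets has nonempty interior in $Z$. By minimality, the $H$-translates of this interior cover $Z$, and finitely many of them suffice. Thus $Z=E'\Lambda$ for a compact set $E'\subset H$. The stabilizer $\Gamma$ of $\Lambda$ in $H$ is therefore cocompact.

*Step 3: the dual vector.* Let $S$ be the union of the blocks of size 1. The character $a_i$ is trivial on $H$ only if $i\in S$. For $i\ne i'$, the character $a_i/a_{i'}$ is trivial on $H$ only if $i,i'\in S$.

The group $\log\Gamma$ spans $\log H$, so it is not contained in a finite union of proper subspaces. Choose $\gamma\in\Gamma$ outside the kernels of all the nontrivial characters just listed.

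If $e\ge2$, then $S=\emptyset$ by (2), and $\gamma$ has distinct eigenvalues. Its characteristic polynomial $f$ on the rational subspace $\mathbb R^{I_1}$ has rational coefficients, and $\ker f(\gamma)=\mathbb R^{I_1}$. Being symmetric, $\gamma$ also preserves $\Lambda^*$. So this kernel contains a nonzero $\delta\in\Lambda^*$. By (2), $I_1$ meets each $J_j$ exactly once, as required.

If $e=1$, then $S\supset I_1$ is nonempty. The image of $\gamma-1$ is $\mathbb R^{S^c}$, so this subspace is rational for $\Lambda$. Let $B_j=\{i\}$ be the last block of size 1. Then
$$\mathbb R^{S^c}+\mathbb R^{I_{j-1}}=\{v:v_i=0\}$$
is rational. So $\Lambda^*$ has a nonzero vector on the $i$-th axis. ∎

## 4. The sign obstruction

**Proposition 4.1.** *We have $\ell=2$.*

*Proof.* Suppose that $\ell\ge3$, and take $\Lambda,\delta$ from Proposition 3.2. Choose lattices $\Lambda_k\to\Lambda$, each a diagonal rescaling of one of our orders. Choose nonzero $\delta^{(k)}\in\Lambda_k^*$ with $\delta^{(k)}\to\delta$.

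The dual of an order lies in its fraction field, so all the numbers $w_i=|\delta_i^{(k)}|$ are positive. Fix $W\ge1$ bounding them for all $i$ and $k$. Fix $\eta>0$ such that no $\Lambda_k$ has a nonzero point in $(-\eta,\eta)^d$.

For $v\in\Lambda_k$ put
$$T_j(v)=\sum_{i\in J_j}\delta_i^{(k)}v_i\qquad(1\le j\le e).$$
For every $\rho\in\mathcal R$ we have $\sum_j\tau_j(\rho)T_j(v)=\delta^{(k)}\cdot(\rho v)\in\mathbb Z$. So $(T_j(v))_j$ lies in the fixed lattice $\mathcal R^*\subset\mathbb R^e$. Hence there is $c>0$, independent of $k$, such that
$$\max_j|T_j(v)|<c\quad\Longrightarrow\quad T_1(v)=0.\tag{3}$$
Fix $\theta>0$ with $\ell\theta W<c$ and $\ell\theta<\eta$.

For each $k$, renumber the coordinates so that $J_1=\{1,\dots,\ell\}$ and $w_1\ge\dots\ge w_\ell$. By the choice of $\delta$, we have $w_2\to0$.

Two of $\delta_1^{(k)},\delta_2^{(k)},\delta_3^{(k)}$ have the same sign. Call their indices $p,p'$, and call the third index $p''$. Define
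$$b_p=\frac\theta{w_p},\qquad b_{p'}=\frac\theta{w_{p'}},\qquad b_{p''}=\frac{\theta w_3}{w_{p''}},\qquad b_i=\theta\quad(i>3).$$

Suppose that $v\in\Lambda_k$ lies in $\prod_i(0,b_i)$. Then $w_iv_i\le\theta W$ for all $i$, so $T_1(v)=0$ by (3). The terms of $T_1(v)$ with indices $p$ and $p'$ have the same sign, whence
$$w_pv_p+w_{p'}v_{p'}\le\sum_{i\in J_1\setminus\{p,p'\}}w_iv_i\le(\ell-2)\theta w_3.$$
As $w_p,w_{p'}\ge w_3$, this gives $v_p,v_{p'}<\ell\theta$. Every other coordinate of $v$ is less than $\theta$. So $v\in(0,\eta)^d$, which is impossible.

The box is therefore empty. Its volume is $\theta^d/(w_1w_2)$, which tends to infinity, while $\operatorname{covol}(\Lambda_k)$ is bounded. This contradicts Lemma 2.4. ∎

## 5. Quadratic extensions of a fixed field

Fix an order $\mathcal R$ in a totally real field $K$ with embeddings $\tau_1,\dots,\tau_e$.

**Lemma 5.1.** *There is $B=B(\mathcal R)$ with the following property. Let $\mathcal O$ be an order in a totally real quadratic extension $F$ of $K$, with $\mathcal O\cap K=\mathcal R$. Then $\mathcal O$ contains $\mathcal R[\sqrt D]$ with index at most $B$, for some $D\in\mathcal R^+$. In particular, $\operatorname{Nm}_{K/\mathbb Q}D\asymp_{\mathcal R}\operatorname{disc}\mathcal O$.*

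*Proof.* The module $\mathcal O/\mathcal R$ is isomorphic to a nonzero ideal of $\mathcal R$. By Minkowski's theorem, it has a cyclic submodule of index at most $\sqrt{\operatorname{disc}\mathcal R}$. Lift a generator to $\omega\in\mathcal O$. With $f=[\mathcal O_K:\mathcal R]$, put $\sqrt D=f(2\omega-\operatorname{Tr}_{F/K}\omega)$. Then $D\in\mathcal R^+$, and $\mathcal R[\sqrt D]$ has index $(2f)^e$ in $\mathcal R+\mathcal R\omega$. ∎

Let $\mathcal D$ be the set of $D\in\mathcal R^+\setminus K^2$ such that $\mathcal R[\sqrt D]$ has index at most $B$ in some $N$-quadratic order. It is stable under multiplication by squares of units of $\mathcal R$.

Consider the torus $\mathbb T=\mathbb R^e/\mathcal R$. Call a point of $\mathbb T$ *algebraic* if its representatives have algebraic coordinates. There are countably many such points. Put
$$P_j(D)=2\sqrt{\tau_j(D)}\,\mathbf e_j\bmod\mathcal R\ \in\mathbb T .$$

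**Lemma 5.2.** *Every point in the closure of $\{P_j(D):D\in\mathcal D,\ \tau_i(D)\ge1\text{ for all }i\}$ is algebraic.*

*Proof.* Take a sequence $D_k\in\mathcal D$ with all conjugates at least 1. Fix signs $s_i=\pm1$, and let $y_k\in\mathbb R^e$ have coordinates $y_{k,i}=s_i\sqrt{\tau_i(D_k)}$. It suffices to show that every limit point of $y_k$ in $\mathbb T$ is algebraic, because $P_j(D_k)$ is the difference of two such sequences.

Along a subsequence, choose $\rho_k\in\mathcal R$ such that $\theta_{k,i}=y_{k,i}-\tau_i(\rho_k)$ converges to $\theta_i$ for each $i$. Put $\omega_k=\sqrt{D_k}-\rho_k$. The two embeddings above $\tau_i$ send $\omega_k$ to $\theta_{k,i}$ and $\theta_{k,i}-2y_{k,i}$. Divide the second of these two coordinates by $2|y_{k,i}|$. For $\alpha,\beta\in\mathcal R$, the two coordinates of $\alpha+\beta\omega_k$ become
$$\begin{pmatrix}1&\theta_{k,i}\\[2pt]\dfrac1{2|y_{k,i}|}&\dfrac{\theta_{k,i}-2y_{k,i}}{2|y_{k,i}|}\end{pmatrix}\begin{pmatrix}\tau_i(\alpha)\\ \tau_i(\beta)\end{pmatrix}.$$

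These matrices are bounded and have determinant $\pm1$. So a subsequence of the rescaled lattices $\mathcal R[\sqrt{D_k}]$ converges. The same then holds for their $N$-quadratic overlattices of index at most $B$.

By Lemma 2.2, the limit of the overlattices is $N$-quadratic. It contains the limits of the rescaled vectors $1$ and $\omega_k$. In the first coordinate above $\tau_i$, these limits have the values $1$ and $\theta_i$. Lemma 2.3 shows that $\theta_i$ is algebraic. ∎

### Proof of Theorem 2.1 and Theorem A

By Proposition 4.1, it remains to exclude $e\ge3$. Lemma 5.1 gives $D_k\in\mathcal D$ with norms tending to infinity. Multiply by squares of units, using Dirichlet's theorem, and pass to a subsequence. We can thus arrange that
$$\sqrt{\tau_1(D_k)}\to h\in(0,\infty),\qquad\tau_i(D_k)\to\infty\quad(i\ge2).$$

Let $u$ be a totally positive unit of $\mathcal R$ with $\tau_1(u)h>1$. The sequence $u^2D_k$ shows that $2\tau_1(u)h\,\mathbf e_1$ lies in the closure considered in Lemma 5.2, with $j=1$.

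If $e\ge3$, the totally positive units have rank at least 2, so their image under $\tau_1$ is dense in $\mathbb R_{>0}$. That closure then contains the image of the whole ray $[2,\infty)\mathbf e_1$. This image is uncountable, a contradiction. ∎

### Proof of Theorem B

Enumerate the real quadratic fields. If the first assertion failed, there would be distinct quartic fields $F_k$ with $m(F_k)\le r$ such that $F_k$ contains none of the first $k$ quadratic fields. This contradicts Theorem 2.1.

For the count, we may therefore fix a real quadratic field $K$ and take $\mathcal R=\mathcal O_K$. Fix a totally positive unit $u$ with $\lambda:=\tau_1(u)>1$.

By Lemma 5.1, each field to be counted is $K(\sqrt D)$ for some $D\in\mathcal D$ of norm $O(X)$. After multiplication by a power of $u^2$, this $D$ lies in
$$\mathcal D_T=\{D\in\mathcal D:\lambda^T\le\sqrt{\tau_j(D)}\le C\lambda^T\text{ for }j=1,2\}$$
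for some integer $T$ with $-O(1)\le T\le O(\log X)$. Here $C$ depends only on $u$. It suffices to prove that $|\mathcal D_T|\ll_\kappa2^{4\kappa T}$ for every $\kappa>0$ and all large $T$.

Let $\Omega\subset\mathbb T$ be the set of limits of $P_1(D_k)$, over all sequences $D_k\in\mathcal D$ whose two conjugates both tend to infinity. It is compact, and it is countable by Lemma 5.2. It is invariant under the automorphism $f$ of $\mathbb T$ given by multiplication by $u$, because $f(P_1(D))=P_1(u^2D)$.

An ergodic invariant probability measure on a countable set is supported on a periodic orbit, and so has entropy zero. Topological entropy is the supremum of the entropies of such measures [Wa, Ch. 8]. So $f|_\Omega$ has topological entropy zero.

Give $\mathbb T$ its flat metric. Choose $\rho>0$ so small that $\operatorname{dist}(s\mathbf e_1,0)=|s|$ whenever $|s|\le\lambda\rho$. By the definition of entropy, there are $n\ge1$ and at most $2^{\kappa n}$ open subsets of $\mathbb T$ that cover $\Omega$ and have diameter less than $\rho$ for the metric
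$$\max_{0\le t<n}\operatorname{dist}(f^tv,f^tv').$$
By the definition of $\Omega$ and compactness, there is an integer $t_0\geq 0$ such that $P_1(D)$ lies in one of these sets whenever $D\in\mathcal D$ and both $\sqrt{\tau_j(D)}\ge\lambda^{t_0}$.

Let $D\in\mathcal D_T$, and put $h=2\sqrt{\tau_1(D)}$. For $|t|\le T-t_0$, the point $f^t(P_1(D))=\lambda^th\,\mathbf e_1$ lies in one of our sets. Record the following data:

- one such set for each $t=t_0-T,\ t_0-T+n,\ t_0-T+2n,\dots$ in this range;
- the interval $[j\rho,(j+1)\rho)$ that contains the bounded number $\lambda^{t_0-T}h$.

There are $O_\kappa(2^{2\kappa T})$ possible records.

Suppose that $D$ and $D'$ have the same record. Then $\operatorname{dist}(\lambda^t(h-h')\mathbf e_1,0)<\rho$ for all $|t|\le T-t_0$. Also $\lambda^t|h-h'|\le\rho$ for $t=t_0-T$. By induction and the choice of $\rho$, this last inequality holds up to $t=T-t_0$. Hence $|h-h'|\ll_\kappa\lambda^{-T}$, and so $|\tau_1(D)-\tau_1(D')|\ll_\kappa1$.

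Thus $\tau_1(\mathcal D_T)$ is covered by $O_\kappa(2^{2\kappa T})$ intervals of length 1. By symmetry, so is $\tau_2(\mathcal D_T)$. A unit square contains $O(1)$ points of $\mathcal R$, and the bound follows. ∎

## 6. The quartic family

### Proof of Theorem C

Let $K=\mathbb Q(\sqrt5)$ and $\mathcal R=\mathbb Z[\varphi]$. Let $\tau_1(\varphi)=\varphi$ and $\tau_2(\varphi)=-1/\varphi$. Put
$$f(X)=X^2+(\varphi^{2n+1}-1)X+\varphi^{2n}.$$

*The order.* We have $\varphi^{2n+1}+\varphi^{-2n-1}=\sqrt5\,\mathsf F_{2n+1}$ and $\varphi+2=\sqrt5\,\varphi$. These identities give
$$\operatorname{disc}f=\varphi^{2n}\cdot\frac{5+\sqrt5}2\cdot(\mathsf F_{2n+1}-2).$$
This element is totally positive. Its norm is $5(\mathsf F_{2n+1}-2)^2$, so it is not a square in $K$. Hence $\mathcal O_n=\mathcal R+\mathcal R\xi$ is a totally real quartic order with the stated discriminant. If $\mathsf F_{2n+1}-2$ is squarefree and prime to 5, then $\operatorname{disc}f$ generates a squarefree ideal of $\mathcal R$, so $\mathcal O_n$ is maximal.

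*The units.* We have $f(0)=\varphi^{2n}$ and $f(1)=\varphi^{2n+2}$, so $\xi$ and $1-\xi$ are units. Above $\tau_1$, the roots of $f$ have positive product and negative sum, so both are negative. Above $\tau_2$, they have positive sum and product in $(0,1)$, and they lie on the same side of 1. So both lie in $(0,1)$.

It follows that $x=-\varphi\xi$ and $y=1-\xi$ are totally positive. Moreover, **any two of $1,x,y$ form an $\mathcal R$-basis of $\mathcal O_n$.**

*A tiling.* Let $\sigma_j^\pm$ be the embeddings above $\tau_j$, labelled so that $|\sigma_j^+(\xi)|>|\sigma_j^-(\xi)|$. For totally positive $\alpha$ put
$$t(\alpha)=\Big(\log\frac{\sigma_1^+(\alpha)}{\sigma_1^-(\alpha)},\ \log\frac{\sigma_2^+(\alpha)}{\sigma_2^-(\alpha)}\Big)\in\mathbb R^2.$$
The vector $t(x)$ has signs $(+,+)$, and $t(y)$ has signs $(+,-)$. So they are linearly independent. The plane is therefore tiled by the translates under $\mathbb Zt(x)+\mathbb Zt(y)$ of the two triangles with vertices
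$$\{t(1),t(x),t(y)\}\qquad\text{and}\qquad\{t(x),t(y),t(xy)\}.$$
Any two vertices of a tile have the form $t(\beta),t(\beta')$, where $\beta,\beta'$ are monomials $x^ay^b$. The pair $\{\beta,\beta'\}$ is a unit multiple of a pair from $\{1,x,y\}$, so it is an $\mathcal R$-basis of $\mathcal O_n$. The two exponent vectors are distinct modulo 2.

Every triangle is covered by the three closed axis-parallel rectangles that have one of its sides as a diagonal. It is enough to check this for an interior point that shares no coordinate with a vertex. If no two vertices lay in opposite quadrants around that point, all three would lie in an open half-plane bounded by a line through it. This is impossible for an interior point.

*Universality.* Let $\alpha\in\mathcal O_n^+$. By the above, there is a pair $\beta,\beta'$ such that each coordinate of $t(\alpha)$ lies between the corresponding coordinates of $t(\beta)$ and $t(\beta')$. Write $\alpha=p\beta+p'\beta'$ with $p,p'\in\mathcal R$.

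For $j=1,2$, the vector $(\sigma_j^+(\alpha),\sigma_j^-(\alpha))$ lies in the cone spanned by the corresponding vectors of $\beta$ and $\beta'$, which are linearly independent. Hence $\tau_j(p),\tau_j(p')\ge0$. So each of $p,p'$ is zero or totally positive.

By Maaß's theorem [Ma], every totally positive element of $\mathcal R$ is a sum of three squares in $\mathcal R$. Up to squares of units, $\beta$ and $\beta'$ are two different entries of the list $1,x,y,xy$. So the stated form represents $\alpha$. ∎

### Maximal orders in the family

Let $z(a)$ be the least positive integer with $a\mid\mathsf F_{z(a)}$. Then $a\mid\mathsf F_k$ if and only if $z(a)\mid k$. For a prime $p$, either $z(p^2)=pz(p)$ or $z(p^2)=z(p)$. In the second case $p$ is called a *Wall–Sun–Sun prime*.

**Proposition 6.1.** *Suppose that the sum of $1/z(p)$ over the Wall–Sun–Sun primes converges, as it does if there are only finitely many. Then infinitely many totally real quartic fields admit a universal diagonal form of rank 12.*

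*Proof.* Since $p\le\mathsf F_{z(p)}$, we have $z(p)\gg\log p$. So the hypothesis gives $\sum_p1/z(p^2)<\infty$, with the sum over all primes. Choose $P$ with $\sum_{p>P}1/z(p^2)<1/8$. Let $M$ be a common multiple of 30 and of the numbers $z(p^2)$ with $p\le P$. Consider $n=Mk$ with $1\le k\le Y$.

For even $n$ we have $\mathsf F_{2n+1}-2=\mathsf F_{n+2}\mathsf L_{n-1}$, where $\mathsf L_j$ denotes the Lucas numbers. This number divides $\mathsf F_{n+2}\mathsf F_{2n-2}$. Since $30\mid n$, the two factors $\mathsf F_{n+2}$ and $\mathsf F_{2n-2}$ are coprime and prime to 5. So $\mathcal O_n$ is maximal unless some $z=z(p^2)$ divides $n+2$ or $2n-2$.

This cannot happen for $p\le P$, because then $z>2$ and $z\mid n$. For $p>P$, each of the two divisibilities confines $k$ to at most one residue class modulo $z$ or $z/2$, and it requires $z\le2MY$. By convergence of the series, only $o(Y)$ primes satisfy $z(p^2)\le2MY$. The number of excluded $k$ is therefore at most
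$$4Y\sum_{p>P}\frac1{z(p^2)}+o(Y)\le\frac Y2+o(Y).$$
So infinitely many $\mathcal O_n$ are maximal, and their discriminants are distinct. ∎

## References

[BK] V. Blomer, V. Kala, *Number fields without $n$-ary universal quadratic forms*, Math. Proc. Cambridge Philos. Soc. 159 (2015), 239–252.

[Ca] J. W. S. Cassels, *An Introduction to the Geometry of Numbers*, Springer, 1959.

[Da] H. Davenport, *Note on a result of Siegel*, Acta Arith. 2 (1937), 262–265.

[Ka1] V. Kala, *Universal quadratic forms and elements of small norm in real quadratic fields*, Bull. Aust. Math. Soc. 94 (2016), 7–14.

[Ka2] V. Kala, *Number fields without universal quadratic forms of small rank exist in most degrees*, Math. Proc. Cambridge Philos. Soc. 174 (2023), 225–231.

[KKOY] V. Kala, S. D. Kominers, M. Oller, P. Yatsyna, *Kitaoka's Conjecture on universal quadratic forms is true*, arXiv:2611.37744.

[KM] V. Kala, M. Melistas, *Universal quadratic forms and Dedekind zeta functions*, Int. J. Number Theory 20 (2024).

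[KY1] V. Kala, P. Yatsyna, *Lifting problem for universal quadratic forms*, Adv. Math. 377 (2021), 107497.

[KY2] V. Kala, P. Yatsyna, *On Kitaoka's conjecture and lifting problem for universal quadratic forms*, Bull. Lond. Math. Soc. 55 (2023), 854–864.

[KYZ] V. Kala, P. Yatsyna, B. Żmija, *Real quadratic fields with a universal quadratic form of given rank have density zero*, arXiv:2302.12080.

[Ki] B. M. Kim, *Universal octonary diagonal forms over some real quadratic fields*, Comment. Math. Helv. 75 (2000), 410–414.

[KKP] B. M. Kim, M.-H. Kim, D. Park, *Real quadratic fields admitting universal lattices of rank 7*, J. Number Theory 233 (2022), 456–466.

[Ma] H. Maaß, *Über die Darstellung total positiver Zahlen des Körpers $R(\sqrt5)$ als Summe von drei Quadraten*, Abh. Math. Sem. Univ. Hamburg 14 (1941), 185–191.

[Man] S. H. Man, *Minimal rank of universal lattices and number of indecomposable elements in real multiquadratic fields*, arXiv:2307.04908.

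[Ol] M. Oller, *Lower bounds on ranks of universal quadratic forms through geometry-of-numbers*, arXiv:2611.17965.

[Wa] P. Walters, *An Introduction to Ergodic Theory*, Springer, 1982.

[Ya1] P. Yatsyna, *A lower bound for the rank of a universal quadratic form with integer coefficients in a totally real number field*, Comment. Math. Helv. 94 (2019), 221–239.

[Ya2] P. Yatsyna, *Universal quadratic forms have unbounded rank in every degree*, arXiv:2611.39917.
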